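\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{fact}{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{con}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\HH}{\mathrm H}
\newcommand{\KK}{\mathrm K}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bff}{\mathbf f}

\begin{document}

\title[Total Koszul homology and multiplicity]{Total Koszul Homology and the Multiplicity of Strongly Cohen-Macaulay Ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

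\begin{abstract}
We bound the total Koszul homology of an ideal of finite colength in an equicharacteristic regular local ring from below in terms of its multiplicity. The constant is given by the Euler zigzag numbers and is optimal in every dimension. It follows that strongly Cohen-Macaulay ideals that are generically complete intersections satisfy a sharp reverse B\'ezout inequality, and that their multiplicity is exponential in the embedding codimension. The extremal ideals also yield the normal distribution of Betti numbers conjectured by Ein, Erman and Lazarsfeld, in the middle row, for varieties of odd dimension.
\end{abstract}

\maketitle

\section*{Introduction}

An ideal is strongly Cohen-Macaulay when its nonzero Koszul homology modules are Cohen-Macaulay. Over a Gorenstein ring this holds for licci ideals, that is, for ideals in the linkage class of a complete intersection \cite{Hu82}. It also holds for Cohen-Macaulay ideals of deviation at most two \cite{AH}. Miller, Rahmati and Striuli \cite{MRS} use duality to deduce the property from weaker conditions on depth.

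Here we ask what the property forces: how far from a complete intersection can a strongly Cohen-Macaulay ideal be? For homogeneous licci ideals there are restrictions on the shifts in the resolution, due to Huneke and Ulrich \cite{HU}; see \cite{HPU} for recent work. We give a sharp answer in terms of multiplicity, for every height and without any grading.

The answer comes from an inequality for arbitrary ideals of finite colength. It involves the Euler numbers, defined by $\sum_d E_dz^d/d!=\sec z+\tan z$; thus $E_1,E_2,\ldots$ are $1,1,2,5,16,61,\ldots$. We write $\lambda$ for length and $e$ for multiplicity. For the following result see Theorems~\ref{thm:lower} and~\ref{thm:sharp}.

\begin{thmA}
Let $(R,\m)$ be a regular local ring of dimension $d\ge1$ containing a field. If $\by=y_1,\dots,y_n$ generates an $\m$-primary ideal $I$, then
\[
\sum_i\lambda(\HH_i(\by))\ \ge\ 2^{\,n-d}\,\frac{E_d}{d!}\;e(I).
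\]
For every $d$ the constant $E_d/d!$ is the best possible.
\end{thmA}

This should be compared with Lech's inequality $\lambda(\HH_0(\by))\ge e(I)/d!$ from \cite{Le}. It should also be compared with Walker's theorem \cite{Wa}, which outside characteristic two bounds the same sum by $2^{n-d}$.

In Section~1 we show that, among generic complete intersections, the strongly Cohen-Macaulay ideals are those whose artinian reductions have the least possible total Koszul homology. Together with Theorem~A this gives the main result; see Theorems~\ref{thm:bezout} and~\ref{thm:sharp}.

\begin{thmB}
Let $R$ be a regular local ring containing an infinite field, and let $I$ be an ideal of height $g\ge1$. Assume that $I$ is strongly Cohen-Macaulay and generically a complete intersection, or that $I$ is licci. Then $I$ contains a regular sequence $\bff=f_1,\dots,f_g$ with
\[
e(R/I)\ \le\ e(R/(\bff))\ \le\ \frac{g!}{E_g}\;e(R/I).
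\]
For every $g$ the constant $g!/E_g$ is the best possible, even for radical strongly Cohen-Macaulay ideals.
\end{thmB}

For reduced Cohen-Macaulay quotients in general the best constant is Lech's $g!$, whereas $g!/E_g<(\pi/2)^g$. If $I\subseteq\m^a$, we obtain $e(R/I)\ge E_ga^g/g!$. If $I\subseteq\m^2$, we obtain $e(R/I)\ge2^{g/2}$ in place of Abhyankar's bound $g+1$; see Corollary~\ref{cor:order}. As far as we know, these statements are new even for licci ideals.

The lower bounds are proved in Section~2. The key point is that total Koszul homology, once normalized, decreases as the ideal grows. Frobenius then reduces the problem to powers of the maximal ideal, where an Euler characteristic can be used. Estimating total homology from a graded Euler characteristic, for instance on the unit circle, is an idea of Deninger and Singhof \cite{DS} and of Avramov and Buchweitz \cite{AB}. The use of Frobenius is modeled on the usual comparison of Hilbert-Kunz and Hilbert-Samuel multiplicities. In Section~3 we prove sharpness by computing the Koszul homology of the ideals $\sum_i(x_i,x_{i+1})^a$.

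Section~4 applies that computation to syzygies. Let $L_a$ be increasingly positive line bundles on a variety of dimension $r$. Ein and Lazarsfeld \cite{EL} showed that the Betti numbers $k_{p,q}(X;L_a)$ are nonzero for almost all $p$ when $1\le q\le r$. Ein, Erman and Lazarsfeld \cite{EEL} conjectured that each of these rows, suitably rescaled, converges to a Gaussian, and they verified this for curves. We know of no earlier case in higher dimension. For the next result see Theorem~\ref{thm:gauss}.

\begin{thmC}
Let $X$ be a projective variety of odd dimension $r\ge3$ over an infinite field. Let $A$ be an ample and globally generated line bundle, and set $L_a=A^{\otimes a}$ and $n=h^0(X,L_a)$. If $a\to\infty$ and $p=n/2+O(\sqrt n)$, then
\[
k_{p,(r+1)/2}(X;L_a)\ \sim\ \frac{E_r}{2^{r+1}\,r!}\;(L_a^r)\binom np ,
\]
and $k_{p,q}(X;L_a)$ is of smaller order for every other $q$.
\end{thmC}

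We now fix notation. The Koszul complex of a sequence $\by$ on a module $M$ is $\KK(\by;M)$. Its total homology is $\HH(\by;M)=\bigoplus_i\HH_i(\by;M)$, and $h(\by;M)$ is the length of this module. We omit $M$ when it is the ring. For a field $k$ we put $P_d=k[x_1,\dots,x_d]$ and $\n=(x_1,\dots,x_d)$, and we identify $\n$-primary ideals with their localizations at $\n$. Finally, $c_d=E_d/d!$. We need two classical descriptions of this number; both can be found in \cite{St}.

\begin{fact}
For $d\ge1$ the polytope $\Pi_d=\{u\in[0,1]^d: u_i+u_{i+1}\le1\text{ for }i<d\}$ has volume $c_d$, and
\[
c_d=2\Big(\frac2\pi\Big)^{d+1}\sum_{j\ge0}\Big(\frac{(-1)^j}{2j+1}\Big)^{d+1}.
\]
\end{fact}

\section{Total Koszul homology and a numerical criterion}

In this section $(R,\m)$ is a noetherian local ring. We introduce a normalized length of Koszul homology and show that it detects the strongly Cohen-Macaulay property.

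For $z\in R$ and $H=\HH(\by;M)$ there is an exact sequence
\begin{equation}\label{eq:les}
0\to H/zH\to\HH(\by,z;M)\to(0:_Hz)\to0 .
\end{equation}
When $H$ has finite length, the two outer terms have equal length. Hence
\begin{equation}\label{eq:double}
h(\by,z;M)=2\lambda(H/zH)\le2h(\by;M),
\end{equation}
with equality if $z\in(\by)$.

\begin{dfn}
Let $I$ be an ideal of finite colength, generated by $\by=y_1,\dots,y_n$. Set
\[
\kappa(I)=2^{\dim R-n}\,h(\by).
\]
\end{dfn}

\begin{lem}\label{lem:kappa}
The number $\kappa(I)$ does not depend on $\by$, and the following hold.
\begin{enumerate}
\item If $I\subseteq J$, then $\kappa(I)\ge\kappa(J)$.
\item If $R\to S$ is flat and local and $S/\m S$ has finite length, then $\kappa(IS)=\lambda_S(S/\m S)\,\kappa(I)$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:double}, appending an element to $\by$ does not increase $2^{-n}h(\by)$, and appending an element of $I$ does not change it. Concatenating two generating sequences gives the independence and (1). For (2), note that $\dim S=\dim R$ and $\HH(\by;S)=\HH(\by)\otimes_RS$.
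\end{proof}

Below, $e(\bx;H)$ is the multiplicity symbol of a sequence $\bx=x_1,\dots,x_s$ in $\m$ with $\lambda(H/\bx H)<\infty$; see \cite[\S4.7]{BH}. It is additive and nonnegative, and it vanishes exactly when $\dim H<s$. With $\bx'=x_2,\dots,x_s$ it satisfies
\[
e(\bx;H)=e(\bx';H/x_1H)-e(\bx';0:_Hx_1).
\]

\begin{lem}\label{lem:cut}
Suppose that $\by$ lies in $\m$, set $H=\HH(\by)$, and assume $\lambda(H/\bx H)<\infty$. Then $h(\by,\bx)\ge e(\bx;H)$, and equality holds if and only if $\bx$ is $H$-regular.
\end{lem}

\begin{proof}
We induce on $s$, the case $s=0$ being trivial. Put $H'=\HH(\by,x_1)$. By induction and \eqref{eq:les},
\[
h(\by,\bx)\ge e(\bx';H')=e(\bx;H)+2e(\bx';0:_Hx_1)\ge e(\bx;H).
\]
If $\bx$ is $H$-regular, then $H'=H/x_1H$ and both inequalities are equalities.

Conversely, assume equality. Then $\bx'$ is $H'$-regular and $e(\bx';0:_Hx_1)=0$. Let $T\subseteq H$ be the submodule of elements killed by a power of $x_1$. As $e(\bx;T)=0$, we get
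\[
e(\bx';T/x_1T)=e(\bx';0:_Hx_1)=0,
\]
so $\dim T/x_1T<s-1$. But $T/x_1T\subseteq H/x_1H\subseteq H'$, and $H'$ is Cohen-Macaulay of dimension $s-1$. Therefore $T/x_1T=0$, and $T=0$. It follows that $x_1$ is $H$-regular and $H'=H/x_1H$.
\end{proof}

\begin{prp}\label{prp:criterion}
Let $R$ be Cohen-Macaulay and let $I$ be an ideal of height $g$ that is generically a complete intersection. Let $\bx$ be an $R$-regular sequence that is a system of parameters of $R/I$. Set $\bar R=R/(\bx)$ and $\bar I=I\bar R$. Then
\[
\kappa(\bar I)\ge e(\bx;R/I),
\]
with equality if and only if $I$ is strongly Cohen-Macaulay.
\end{prp}

\begin{proof}
Let $\by=y_1,\dots,y_n$ generate $I$ and put $H=\HH(\by)$. If $\p\supseteq I$ is a prime of height $g$, then $I_\p$ is a complete intersection, so $\lambda(H_\p)=2^{n-g}\lambda((R/I)_\p)$. The associativity formula gives $e(\bx;H)=2^{n-g}e(\bx;R/I)$. Since $\bx$ is $R$-regular, we also have $h(\by,\bx)=h(\by;\bar R)=2^{n-g}\kappa(\bar I)$.

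Every nonzero $\HH_i(\by)$ has the same dimension as $R/I$. Thus $I$ is strongly Cohen-Macaulay precisely when $\bx$ is $H$-regular, and Lemma~\ref{lem:cut} applies.
\end{proof}

For licci ideals, the next statement belongs to the circle of ideas in Huneke's study of lengths of Koszul homology under linkage \cite{Hu84}.

\begin{cor}\label{cor:equal}
Let $R$ be Gorenstein. Assume that $I$ is strongly Cohen-Macaulay and generically a complete intersection, or that $I$ is licci. For $\bx$ as above, $\kappa(\bar I)=\lambda(\bar R/\bar I)$.
\end{cor}

\begin{proof}
The first case follows from the proposition, as $R/I$ is Cohen-Macaulay.

Let $I$ be licci. By the theory of generic links \cite[2.9 and 2.17]{HU}, the pair $(R,I)$ has a deformation $(R',I')$ in which $I'$ is licci and generically a complete intersection. This means that $R'$ is a Gorenstein local ring with a sequence $\mathbf z$, regular on $R'$ and on $R'/I'$, such that $R=R'/(\mathbf z)$ and $I=I'R$. By \cite{Hu82} the ideal $I'$ is strongly Cohen-Macaulay. Apply the first case to $I'$ and to $\mathbf z$ followed by a lifting of $\bx$.
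\end{proof}

\section{The lower bounds}

We start with the powers of the maximal ideal of a polynomial ring, and then reduce the general case to this one.

\begin{lem}\label{lem:powers}
For $\n\subseteq P_d$ one has
\[
\kappa(\n^a)\ge\Big(\sin\frac\pi{2a}\Big)^{-d}\quad\text{for all }a\ge1,
\qquad\text{and}\qquad
\liminf_{a\to\infty}\frac{\kappa(\n^a)}{a^d}\ge c_d .
\]
\end{lem}

\begin{proof}
If $\by$ consists of $n$ forms of degree $a$ and generates an $\n$-primary ideal, then
\begin{equation}\label{eq:euler}
\sum_{i,j}(-1)^i\dim_k\HH_i(\by)_j\,t^j=(1-t^a)^{n-d}\,(1+t+\dots+t^{a-1})^d .
\end{equation}
Let $\epsilon\colon\mathbb Z\to\mathbb C$ satisfy $|\epsilon(j)|\le1$ and $\epsilon(j+a)=-\epsilon(j)$. Let $\Phi$ be the linear functional with $\Phi(t^j)=\epsilon(j)$. Then $\Phi((1-t^a)F)=2\Phi(F)$ for every polynomial $F$. Applied to the left side of \eqref{eq:euler}, $\Phi$ has absolute value at most $h(\by)$. Taking for $\by$ the monomials of degree $a$, we obtain
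\[
\kappa(\n^a)\ \ge\ \Big|\sum_{u\in\{0,\dots,a-1\}^d}\epsilon(u_1+\dots+u_d)\Big| .
\]
The choice $\epsilon(j)=\exp(\pi\mathrm i j/a)$ gives the first inequality.

For the second, let $\sigma(x)$ be the sign of $\cos\pi x$ and take $\epsilon(j)=\sigma(j/a-d/2)$. After division by $a^d$, the sum is a Riemann sum for the integral of $\sigma(u_1+\dots+u_d)$ over $Q=[-\frac12,\frac12]^d$. The Fourier series
\[
\sigma(x)=\frac4\pi\sum_{j\ge0}\frac{(-1)^j}{2j+1}\cos\big((2j+1)\pi x\big)
\]
converges boundedly, so it may be integrated term by term. Moreover,
\[
\int_Q\cos\big((2j+1)\pi(u_1+\dots+u_d)\big)\,du=\Big(\frac{2(-1)^j}{(2j+1)\pi}\Big)^d .
\]
By the fact from the introduction, the integral of $\sigma(u_1+\dots+u_d)$ equals $c_d$.
\end{proof}

\begin{thm}\label{thm:lower}
Let $(R,\m)$ be a regular local ring of dimension $d\ge1$ containing a field. Then $\kappa(I)\ge c_d\,e(I)$ for every $\m$-primary ideal $I$.
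\end{thm}

\begin{proof}
Neither side changes under completion or extension of a coefficient field. So we may assume that $R=k[[x_1,\dots,x_d]]$ with $k$ infinite.

Suppose first that $k$ has characteristic $p>0$. Choose a reduction of $I$ generated by a system of parameters $\bff$, say $I^{b+1}=(\bff)I^b$. The map $(P_d)_\n\to R$ sending $x_i$ to $f_i$ is flat, and its closed fiber has length $\lambda(R/(\bff))=e(I)$.

Let $q>b$ be a power of $p$. The $q$th power map of $R$ is flat, with closed fiber of length $q^d$. Since $I^{[q]}\subseteq I^q\subseteq(\bff)^{q-b}$, Lemma~\ref{lem:kappa} yields
\[
q^d\kappa(I)=\kappa(I^{[q]})\ \ge\ \kappa\big((\bff)^{q-b}\big)=e(I)\,\kappa(\n^{q-b}).
\]
Divide by $q^d$, let $q$ grow, and use Lemma~\ref{lem:powers}.

Now let $k$ have characteristic zero. Choose polynomial generators $\by$ of $I$ that include all monomials of some large degree. Let $\Lambda\subseteq k$ be a finitely generated ring containing their coefficients. The modules $\HH_i(\by;\Lambda[x_1,\dots,x_d])$ are finite over $\Lambda$, so after inverting an element of $\Lambda$ they are free. Their formation then commutes with any base change of $\Lambda$.

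Let $k'$ be the residue field of a maximal ideal of $\Lambda$; it is a finite field. The ideal $I'$ generated by $\by$ in $k'[[x_1,\dots,x_d]]$ satisfies $\kappa(I')=\kappa(I)$. Each $\Lambda[x_1,\dots,x_d]/(\by)^j$ is finite over $\Lambda$, so its fiber over $k'$ has dimension at least that of its fiber over $k$. Hence $e(I')\ge e(I)$, and the first case completes the proof.
\end{proof}

\begin{thm}\label{thm:bezout}
Let $R$ be a regular local ring containing an infinite field, and let $I$ be an ideal of height $g\ge1$. Assume that $I$ is strongly Cohen-Macaulay and generically a complete intersection, or that $I$ is licci. Then there is a regular sequence $\bff$ of length $g$ in $I$ with
\[
c_g\,e(R/(\bff))\le e(R/I)\le e(R/(\bff)).
\]
\end{thm}

\begin{proof}
As the residue field is infinite, there is a part $\bx$ of a regular system of parameters of $R$ that generates a minimal reduction of the maximal ideal of $R/I$. The ring $\bar R=R/(\bx)$ is regular of dimension $g$. By Corollary~\ref{cor:equal},
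\begin{equation}\label{eq:ekappa}
e(R/I)=\lambda(\bar R/\bar I)=\kappa(\bar I).
\end{equation}
Choose $f_1,\dots,f_g\in I$ whose images generate a reduction of $\bar I$. Then $\bff,\bx$ is a system of parameters of $R$, so $\bff$ is regular, and
\[
e(R/(\bff))\le\lambda(R/(\bff,\bx))=e(\bar I)\le\kappa(\bar I)/c_g
\]
by Theorem~\ref{thm:lower}. The remaining inequality holds because $R/I$ is a quotient of $R/(\bff)$ of the same dimension.
\end{proof}

\begin{cor}\label{cor:order}
In the situation of Theorem~\ref{thm:bezout}, if $I\subseteq\m^a$, then
\[
e(R/I)\ \ge\ \max\Big\{\frac{E_g}{g!}\,a^g,\ \Big(\sin\frac\pi{2a}\Big)^{-g}\Big\}.
\]
In particular, $e(R/I)\ge2^{g/2}$ if $I\subseteq\m^2$.
\end{cor}

\begin{proof}
The first bound follows from $e(R/(\bff))\ge a^g$. For the second, \eqref{eq:ekappa} and Lemma~\ref{lem:kappa} give $e(R/I)\ge\kappa(\m^a\bar R)=\kappa(\n^a)$, where $\n\subseteq P_g$. Now use Lemma~\ref{lem:powers}.
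\end{proof}

\begin{rmk}
Consider $s$ general points in $\mathbb P^g$. Their ideal is Cohen-Macaulay, and its initial degree $a$ is the least integer with $s<\binom{a+g}g$. Thus $s\sim a^g/g!$. It follows that the constant $g!$ cannot be lowered for reduced Cohen-Macaulay quotients in general. Since $E_g\ge2$ for $g\ge3$, it also follows that for each $g\ge3$ the ideal is strongly Cohen-Macaulay for only finitely many $s$.
\end{rmk}

\section{Zigzag ideals and sharpness}

This section shows that the constants above cannot be improved. The field $k$ is arbitrary.

\begin{con}\label{con:zigzag}
Fix $a\ge1$. Put $J_1=(x_1^a)\subseteq P_1$ and, for $d\ge2$,
\[
J_d=(x_1,x_2)^a+(x_2,x_3)^a+\dots+(x_{d-1},x_d)^a\subseteq P_d .
\]
This ideal is generated by $n_d=(d-1)a+1$ monomials of degree $a$. We write $V_d$ for the total Koszul homology on these monomials.

Since $(x_1^a,\dots,x_d^a)\subseteq J_d\subseteq\n^a$, one has $e(J_d)=a^d$. The monomials outside $J_d$ have as exponents the set $Z_d=(a-1)\Pi_d\cap\mathbb Z^d$. Therefore
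\[
\lambda(P_d/J_d)=|Z_d|\sim c_da^d\qquad\text{as }a\to\infty .
\]
\end{con}

We compute $V_d$ by adding one variable at a time. This rests on the case of two variables.

\begin{lem}\label{lem:two}
If $I\subseteq k[x,y]$ is a monomial ideal of finite colength, then $\kappa(I)=\lambda(k[x,y]/I)$.
\end{lem}

\begin{proof}
We induce on the colength; for the unit ideal both sides vanish. Otherwise write $I=(y^j,xv_1,\dots,xv_m)$, with $j\ge1$ and monomials $v_i$. Set $I'=(y^j,\bv)$ and $N=k[x,y]/(y^j)$. Then $\kappa(I)=2^{1-m}h(x\bv;N)$ and $\kappa(I')=2^{1-m}h(\bv;N)$.

The complex $\KK(\bv;N)$ is free over $k[x]$ of total rank $2^mj$, and its homology has finite length. So its module $B$ of boundaries is free of rank $2^{m-1}j$, and the component $B_0$ has rank $j$. The complex $\KK(x\bv;N)$ has the same cycles, and its boundaries are $xB$. Hence
\[
h(x\bv;N)=h(\bv;N)+2^{m-1}j
\quad\text{and}\quad
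\lambda(N/x\bv N)=\lambda(N/\bv N)+j .
\]
Thus both $\kappa$ and the colength drop by $j$ in passing from $I$ to $I'$.
\end{proof}

\begin{prp}\label{prp:zigzag}
As an ungraded $k[x_d]$-module, $V_d$ is a direct sum of $2^{n_d-d}$ copies of $P_d/J_d$.
\end{prp}

\begin{proof}
This is clear for $d=1$. Let $d\ge2$ and write $x=x_d$ and $y=x_{d-1}$. The generators of $J_d$ are those of $J_{d-1}$ together with
\[
\bu=x^a,\ x^{a-1}y,\ \dots,\ xy^{a-1}.
\]
The Koszul complex of $J_d$ is therefore $C\otimes_{k[y]}\KK(\bu;k[x,y])$, where $C$ is the Koszul complex of $J_{d-1}$ over $P_{d-1}$. Now $C$ is a complex of graded free modules over the principal ideal domain $k[y]$. So there is a homogeneous $k[y]$-linear quasi-isomorphism from $C$ to its homology $V_{d-1}$. It induces an isomorphism of $k[x]$-modules
\begin{equation}\label{eq:transfer}
V_d\cong\HH(\bu;V_{d-1}\otimes_kk[x])
\end{equation}
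that preserves the total homological degree and the internal degree.

For $1\le j\le a$ put $N_j=k[x,y]/(y^j)$ and $H=\HH(\bu;N_j)$. By \eqref{eq:double} and Lemma~\ref{lem:two}, for every $b\ge1$,
\[
2\lambda(H/x^bH)=h(y^j,\bu,x^b;k[x,y])=2^{a}\lambda\big(N_j/(\bu,x^b)N_j\big).
\]
A finite $k[x]$-module $H$ killed by a power of $x$ is determined by the lengths of the quotients $H/x^bH$. Hence, as $k[x]$-modules,
\begin{equation}\label{eq:leaf}
\HH(\bu;N_j)\cong(N_j/\bu N_j)^{2^{a-1}} .
\end{equation}

Set $N=(P_{d-1}/J_{d-1})\otimes_kk[x]$. As a $k[x,y]$-module, $N$ is a direct sum of modules $N_j$, and $N/\bu N=P_d/J_d$. By induction, $V_{d-1}\otimes_kk[x]$ is a sum of $2^{n_{d-1}-d+1}$ copies of $N$. Since $n_d=n_{d-1}+a$, the claim follows from \eqref{eq:transfer} and \eqref{eq:leaf}.
\end{proof}

\begin{thm}\label{thm:sharp}
Fix $d\ge1$ and let $a\to\infty$.
\begin{enumerate}
\item One has $\kappa(J_d)=\lambda(P_d/J_d)$, and both $\kappa(J_d)/e(J_d)$ and $\kappa(\n^a)/e(\n^a)$ tend to $c_d$.
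\item The polarization of $J_d$, localized at the homogeneous maximal ideal, is a radical strongly Cohen-Macaulay ideal of height $d$ and multiplicity $|Z_d|\sim c_da^d$. Every complete intersection of height $d$ contained in it has multiplicity at least $a^d$.
\end{enumerate}
Consequently, the constants in Theorems~\ref{thm:lower} and~\ref{thm:bezout} are optimal.
\end{thm}

\begin{proof}
The equality in (1) is immediate from Proposition~\ref{prp:zigzag}. The limits follow from Construction~\ref{con:zigzag}, Lemma~\ref{lem:powers}, and the inequality $\kappa(\n^a)\le\kappa(J_d)$.

The polarization $I$ is a squarefree monomial ideal in a polynomial ring $R$, so it is generically a complete intersection. There are linear forms $\bx$, regular on $R$ and on $R/I$, with $\bar R=P_d$ and $\bar I=J_d$. Thus $R/I$ has multiplicity $e(\bx;R/I)=|Z_d|$. This equals $\kappa(\bar I)$ by (1), so Proposition~\ref{prp:criterion} shows that $I$ is strongly Cohen-Macaulay. The last assertion of (2) holds because $I$ is generated in degree $a$.
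\end{proof}

\begin{rmk}
One can check that the polarization of $J_d$ is the facet ideal of a simplicial tree. Its strong Cohen-Macaulayness is therefore also a consequence of work of Faridi \cite{Fa}, and for $a=2$ of Villarreal \cite{Vi}. The proof above is independent of these results, and its finer output is needed in the next section.

For $g=3$ the constant $3$ is already optimal for licci ideals. Indeed, the submaximal Pfaffians of a generic alternating matrix of size $2a+1$ have degree $a$ and define a ring of multiplicity $a(a+1)(2a+1)/6$. We do not know the best constant for licci ideals when $g\ge4$, nor whether Theorem~\ref{thm:lower} holds in mixed characteristic.
\end{rmk}

\section{Syzygies of embeddings of large degree}

The monotonicity in Lemma~\ref{lem:kappa} holds degree by degree. So the zigzag ideals, which have few generators, bound the Betti numbers of any embedding of large degree. To use this we must locate their Koszul homology.

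For a sequence of forms of degree $a$, we give an element of $\HH_i$ of internal degree $j$ the \emph{weight} $j-ia$. Decompose each homology module in $V_d$ as a direct sum of graded cyclic $k[x_d]$-modules, and call the summands \emph{strings}. A string has length $l\le a$ and occupies consecutive weights $w,\dots,w+l-1$. Its \emph{center} is $c=w+(l-1)/2$.

For $d\ge2$, Proposition~\ref{prp:zigzag} says that each $u\in Z_{d-1}$ accounts for $2^{n_d-d}$ strings of length $a-u_{d-1}$. The number of strings is thus
\[
s_d=2^{n_d-d}|Z_{d-1}|\sim2^{n_d-d}c_{d-1}a^{d-1}.
\]
The proportion of strings of length at most $\eta a$ is at most $\eta/c_{d-1}+o(1)$. For $d=1$ there is a single string, so $s_1=1$.

\begin{lem}\label{lem:center}
Fix $d\ge1$ and $\varepsilon>0$. As $a\to\infty$, all but $o(s_d)$ strings of $V_d$ have their center within $\varepsilon a$ of $da/2$.
\end{lem}

\begin{proof}
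For $d=1$ the only string has center $(a-1)/2$. Let $d\ge2$; we may assume $\varepsilon<1/2$.

We first locate the centers modulo $2a$. Put $\theta=\pi/2a$ and evaluate \eqref{eq:euler} at $t=\exp(2\mathrm i\theta)$, so that $t^a=-1$. On the left, a string contributes $\exp(2\mathrm i\theta c)\sin(l\theta)/\sin\theta$. The right side is $2^{n_d-d}\exp(\mathrm i\theta d(a-1))(\sin\theta)^{-d}$. Therefore
\begin{equation}\label{eq:cos}
\sum_{\text{strings}}\sin(l\theta)\cos\big(\theta(2c-d(a-1))\big)=2^{n_d-d}(\sin\theta)^{1-d}.
\end{equation}
On the other hand,
\[
\sum_{\text{strings}}\sin(l\theta)=2^{n_d-d}\sum_{u\in Z_{d-1}}\cos(u_{d-1}\theta)\ \sim\ 2^{n_d-d}a^{d-1}\int_{\Pi_{d-1}}\cos\frac{\pi u_{d-1}}2\,du .
\]
Since $\int_0^{1-v}\cos(\pi u/2)\,du=(2/\pi)\cos(\pi v/2)$, integrating out one variable at a time shows that the last integral is $(2/\pi)^{d-1}$. So this sum is asymptotic to the right side of \eqref{eq:cos}. Subtracting, we get
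\[
\sum_{\text{strings}}\sin(l\theta)\Big(1-\cos\big(\theta(2c-d(a-1))\big)\Big)=o(s_d).
\]
All terms are nonnegative, and $\sin(l\theta)\ge\eta$ when $l\ge\eta a$. As $\eta>0$ is arbitrary, all but $o(s_d)$ centers lie within $\varepsilon a$ of the set $da/2+2a\mathbb Z$.

It remains to show that all but $o(s_d)$ centers lie within $3a/2$ of $da/2$. By \eqref{eq:transfer} and \eqref{eq:leaf}, a string of $V_{d-1}$ of length $l$ and center $c$ contributes to $V_d$ a shifted copy of $\HH(\bu;N_l)$, consisting of $2^{a-1}l$ strings. The first element $x^a$ of $\bu$ is regular on $N_l$. Hence $\HH(\bu;N_l)$ is a Koszul homology of $N_l/x^aN_l$, and its weights lie in $[0,a+l-2]$. After the shift they lie in $[c-a/2,\,c+3a/2]$.

If $|c-(d-1)a/2|\le a/2$, this interval lies within $3a/2$ of $da/2$. By induction on $d$, only $o(s_{d-1})$ strings of $V_{d-1}$ violate this condition. They contribute $o(2^aa\,s_{d-1})=o(s_d)$ strings to $V_d$.
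\end{proof}

Recall that $k_{p,q}(X;L)$ is the dimension of the homology of
\[
\textstyle\bigwedge^{p+1}W\otimes H^0(L^{q-1})\to\bigwedge^pW\otimes H^0(L^q)\to\bigwedge^{p-1}W\otimes H^0(L^{q+1}),
\]
where $W=H^0(X,L)$.

\begin{thm}\label{thm:gauss}
Let $X$, $A$, $L_a$ and $n$ be as in Theorem~C, and put $\gamma=2^{-r-1}c_r\,(L_a^r)$. If $a\to\infty$ and $p=n/2+O(\sqrt n)$, then
\[
\frac{k_{p,q}(X;L_a)}{\gamma\binom np}\ \longrightarrow\
\begin{cases}1&\text{if }q=(r+1)/2,\\ 0&\text{otherwise.}\end{cases}
\]
In particular, if $(2p-n)/\sqrt n\to x$, then
\[
\frac{\sqrt{\pi n/2}}{2^{n}\gamma}\;k_{p,(r+1)/2}(X;L_a)\ \longrightarrow\ \exp(-x^2/2).
\]
\end{thm}

\begin{proof}
Set $d=r+1$, which is even, and $m=n_d$. Let $\delta_q$ be $1$ for $q=d/2$ and $0$ otherwise. Choose $d$ sections of $A$ without common zeros. They make the section ring $M=\bigoplus_{j\ge0}H^0(X,A^{\otimes j})$ a finite graded extension of $P_d$, of rank $D=(A^r)$. Let $\by$ be the $m$ monomial generators of $J_d$, and extend $\by$ to a basis $\mathbf w$ of $M_a$. Then $k_{p,q}=k_{p,q}(X;L_a)$ is the dimension of the part of weight $qa$ of $\HH_p(\mathbf w;M)$. Let $h_{i,q}$ be the corresponding dimension for $\HH_i(\by;M)$.

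We have $h_{i,q}=0$ for $q<0$. For large $a$ we also have $h_{i,q}=0$ for $q>d$. To see this, let $F$ be a finite graded free resolution of $M$ over $P_d$. Then $\HH(\by;M)$ is the Koszul homology of the remaining monomials on the complex $F/(x_1^a,\dots,x_d^a)F$. Its weights are therefore at most $d(a-1)+O(1)$.

We claim that, for $0\le q\le d$,
\begin{equation}\label{eq:hq}
2^{-m}\sum_ih_{i,q}=\gamma\,(\delta_q+o(1)).
\end{equation}
Fix an integer $b$. The dimension of $V_d$ in weight $qa-b$ is the number of strings through that weight. Strings have length at most $a$, and short strings are rare. So by Lemma~\ref{lem:center} this number is $s_d(\delta_q+o(1))$.

There is an exact sequence of graded modules
\[
0\to\bigoplus_{\nu=1}^DP_d(-b_\nu)\to M\to T\to0
\]
with $\dim T\le r$. In any weight of size $O(a)$, the whole complex $\KK(\by;T)$ has dimension $2^mO(a^{r-1})$. The long exact sequence in homology now gives
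\[
\sum_ih_{i,q}=Ds_d(\delta_q+o(1))+2^mO(a^{r-1}).
\]
Since $2^{-m}Ds_d\sim2^{-d}c_rDa^r=\gamma$, this proves \eqref{eq:hq}.

Next put
\[
U_{p,q}=\sum_ih_{i,q}\binom{n-m}{p-i}.
\]
Append the other $n-m$ elements of $\mathbf w$ to $\by$ one at a time, and use the graded form of \eqref{eq:les}. This gives, for all $p$, $q$ and $N$,
\begin{equation}\label{eq:U}
0\le k_{p,q}\le U_{p,q}
\qquad\text{and}\qquad
\sum_q(-1)^qk_{N-q,q}=\sum_q(-1)^qU_{N-q,q}.
\end{equation}
The second relation compares Euler characteristics in internal degree $Na$.

Now $m=O(a)$, while $n$ has the order of $a^r$ with $r\ge3$. Hence $m=o(\sqrt n)$. By the de Moivre-Laplace theorem,
\[
\binom{n-m}{p'-i}\sim2^{-m}\binom np
\]
uniformly for $0\le i\le m$ and $|p'-p|\le d$. With \eqref{eq:hq} this yields $U_{p',q}=\gamma\binom np(\delta_q+o(1))$.

The inequality in \eqref{eq:U} now proves the assertion for $q\ne d/2$. The equality in \eqref{eq:U}, with $N=p+d/2$, then proves it for $q=d/2$. The final statement is the normal approximation to $\binom np$.
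\end{proof}

\begin{rmk}
For the $a$th Veronese embedding of $\mathbb P^3$, the theorem gives $k_{p,2}\sim\frac{a^3}{48}\binom np$. For the rows other than the middle one it gives only an upper bound, and it says nothing in even dimension. Those cases of the conjecture in \cite{EEL} are not settled here.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{AB} L.~L.~Avramov and R.-O.~Buchweitz, \emph{Lower bounds for Betti numbers}, Compositio Math. \textbf{86} (1993), 147--158.

\bibitem{AH} L.~L.~Avramov and J.~Herzog, \emph{The Koszul algebra of a codimension $2$ embedding}, Math. Z. \textbf{175} (1980), 249--260.

\bibitem{BH} W.~Bruns and J.~Herzog, \emph{Cohen-Macaulay rings}, Cambridge University Press, 1993.

\bibitem{DS} C.~Deninger and W.~Singhof, \emph{On the cohomology of nilpotent Lie algebras}, Bull. Soc. Math. France \textbf{116} (1988), 3--14.

\bibitem{EEL} L.~Ein, D.~Erman, and R.~Lazarsfeld, \emph{Asymptotics of random Betti tables}, J. Reine Angew. Math. \textbf{702} (2015), 55--75.

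\bibitem{EL} L.~Ein and R.~Lazarsfeld, \emph{Asymptotic syzygies of algebraic varieties}, Invent. Math. \textbf{190} (2012), 603--646.

\bibitem{Fa} S.~Faridi, \emph{The facet ideal of a simplicial complex}, Manuscripta Math. \textbf{109} (2002), 159--174.

\bibitem{Hu82} C.~Huneke, \emph{Linkage and the Koszul homology of ideals}, Amer. J. Math. \textbf{104} (1982), 1043--1062.

\bibitem{Hu84} C.~Huneke, \emph{Numerical invariants of liaison classes}, Invent. Math. \textbf{75} (1984), 301--325.

\bibitem{HPU} C.~Huneke, C.~Polini, and B.~Ulrich, \emph{Restrictions on the Betti tables of licci ideals}, arXiv:2608.06019.

\bibitem{HU} C.~Huneke and B.~Ulrich, \emph{The structure of linkage}, Ann. of Math. \textbf{126} (1987), 277--334.

\bibitem{Le} C.~Lech, \emph{Note on multiplicities of ideals}, Ark. Mat. \textbf{4} (1960), 63--86.

\bibitem{MRS} C.~Miller, H.~Rahmati, and J.~Striuli, \emph{Duality for Koszul homology over Gorenstein rings}, arXiv preprint, December 2011.

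\bibitem{St} R.~P.~Stanley, \emph{A survey of alternating permutations}, Contemp. Math. \textbf{531} (2010), 165--196.

\bibitem{Vi} R.~H.~Villarreal, \emph{Cohen-Macaulay graphs}, Manuscripta Math. \textbf{66} (1990), 277--293.

\bibitem{Wa} M.~E.~Walker, \emph{Total Betti numbers of modules of finite projective dimension}, Ann. of Math. \textbf{186} (2017), 641--646.

\end{thebibliography}

\end{document}
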